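\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\title{Extended states at arbitrary disorder \\ for three-dimensional Pauli and Dirac operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{{\bf P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Uu}{{\cal U}}
\newcommand{\Mm}{{\cal M}}
\newcommand{\Nn}{{\cal N}}
\newcommand{\Kk}{{\cal K}}
\newcommand{\Xx}{{\cal X}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Rr}{{\cal R}}
\newcommand{\Ss}{{\cal S}}
\newcommand{\TV}{{\mathcal T}}
\newcommand{\TVh}{\hat{{\mathcal T}}}
\newcommand{\om}{\omega}
\newcommand{\one}{{\bf 1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Wind}{Wind}
\DeclareMathOperator{\mult}{mult}
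\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\bew}{\noindent{\bf Proof:}\ }
\newcommand{\eb}{\hfill $\Box$\vspace{.2cm}}

\begin{document}

\maketitle

\begin{abstract}
For the Pauli and Dirac operators on $\RR^3$ with an ergodic random magnetic field of non-zero mean, it is proven that the absolutely continuous spectrum is that of the free operator and has infinite multiplicity, however strong the disorder is. For the massless Dirac operator an ergodic electric potential of any strength can be added. In a class of Anderson-type models the spectrum is moreover purely absolutely continuous.
\end{abstract}

\section{Introduction}

Absolutely continuous spectrum is known for very few operators with homogeneous disorder in three dimensions. For the lattice Anderson model its existence is the first of Simon's problems \cite{Sim}. It has long been known on trees \cite{Kle}, and a recent preprint \cite{OAI} obtains it on $\ZZ^d$, $d\geq 3$, on one energy interval and for weak, independent and uniformly distributed potentials. The rigorous work on random magnetic fields and on multidimensional random Dirac operators has mainly concerned localization, see \cite{Erd,EH,BCZ}. This article settles the extended states problem for a spin $\frac12$ particle in $\RR^3$ in a random magnetic field of non-zero mean, at all energies and for every disorder strength.

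The central object is the Weyl operator
$$
D_\om\;=\;\sigma\cdot(-\imath\nabla-A_\om)+V_\om
$$
on $L^2(\RR^3,\CC^2)$. The magnetic field $B_\om=\curl A_\om$ and the Hermitian matrix potential $V_\om$ are stationary and ergodic, $B_\om$ is continuous, and their local suprema have a finite fourth moment. Suppose that $\bar B=\EE\,B_\om(0)\neq 0$. The main result (Theorem~\ref{thm-ac}) is that almost surely
$$
\sigma_{\rm ac}(D_\om)\;=\;\RR\;,
$$
with infinite multiplicity at almost every energy. For Anderson-type models in which each cell carries an independent electric or vector potential of random shape, there is no singular spectrum (Theorem~\ref{thm-pure}). Both statements pass to the massless Dirac operator. In a purely magnetic environment they also pass to the massive Dirac operator and to the Pauli operator $(-\imath\nabla-A_\om)^2-\sigma\cdot B_\om$ (Corollary~\ref{cor-Pauli}). To the author's knowledge, no such result was available for these operators with ergodic disorder in all three directions.

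\vspace{.2cm}

The physical mechanism is the chiral magnetic effect \cite{Vil,NN}. The lowest Landau band of the clean Weyl operator propagates in one direction only, and the resulting current survives disorder. More precisely, with $\TV$ the trace per unit volume,
$$
\TV(\sigma f(D))\;=\;\frac{\bar B}{4\pi^2}\int f(E)\,dE
$$
(Theorem~\ref{thm-current}). It has been predicted that a single Weyl node cannot be localized \cite{AB,KO}. The closest earlier work is that of Solomon and Yee \cite{SY}. For constant fields they derive the above formula by a formal heat kernel expansion and argue that the states are extended. The formula by itself does not decide between absolutely continuous and singular continuous spectrum.

\vspace{.2cm}

The hypotheses of Theorem~\ref{thm-ac} involve no smallness, independence or regularity of the distribution. They cover Gaussian, Poisson and Bernoulli disorder, and quasi-periodic fields with arbitrary frequencies. On the other hand, nothing is proven about the spectral type for $\bar B=0$, for spinless particles, or for massive particles in an electric potential. The proof of purity uses infinitely many random couplings per cell.

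\vspace{.2cm}

The starting point of the proof is an idea of Kellendonk and Schulz-Baldes \cite{KS}. They identify the edge current of a half-plane Hamiltonian $H$ with the winding number of $\exp(-2\pi\imath\,G(H))$, where $G$ is a switch function in a bulk gap. Here the same unitary is used without a boundary and without a gap, and the winding number is taken per unit area. For a unitary with traceclass flux through a cut, Asch, Bourget and Joye \cite{ABJ} showed that a non-zero index implies absolutely continuous spectrum, and this was applied to edge states in \cite{BW,BY}. Their argument rests on traceclass scattering theory. In the present case the flux through a plane is infinite, and the Kato--Rosenblum theorem in its usual form fails for semifinite traces \cite{LSSW}. The substitute is Theorem~\ref{thm-wind}, which is based on M\"obius transforms of the unitary. The proof of purity (Sections~\ref{sec-boundary} to~\ref{sec-pure}) extends a principle of Jak\v{s}i\'c and Last \cite{JL} from rank one perturbations to perturbations of infinite rank and indefinite sign. For quasi-one-dimensional Dirac operators that principle was used in \cite{SS}.

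\section{Weyl Hamiltonians}
\label{sec-Ham}

Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices and $D_0=-\imath\sigma\cdot\nabla$. A {\it Weyl operator} is an operator $D=D_0+Z$ on $L^2(\RR^3,\CC^2)$, where $Z$ is a locally bounded measurable function with values in the Hermitian matrices. It is essentially self-adjoint on $C_c^\infty$, its domain lies in $H^1_{\rm loc}$, and $e^{\imath tD}$ propagates supports with speed at most $1$ \cite{Che}. A Lipschitz function $h$ satisfies $[h,D]=\imath\sigma\cdot\nabla h$, so that
\begin{equation}
\label{eq-Duhamel}
[h,f(D)]\;=\;-\int dt\,\hat f(t)\int_0^t ds\;e^{\imath sD}\,(\sigma\cdot\nabla h)\,e^{\imath(t-s)D}
\end{equation}
for $f(E)=\int dt\,\hat f(t)e^{\imath tE}$ in $C_c^\infty(\RR)$. In particular $\sigma$ is the velocity operator.

If $Z$ is smooth, a solution of $(D-E)\psi=0$ in a ball is smooth and locally satisfies $|\Delta\psi|\leq c(|\psi|+|\nabla\psi|)$. By unique continuation \cite{Aro}, it then either vanishes identically or is non-zero on a dense open set.

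\vspace{.2cm}

Let $\RR^3$ act measurably and ergodically on a standard probability space $(\Omega,\PP)$, preserving $\PP$. Let $B_\om(x)\in\RR^3$ and $V_\om(x)=V_\om(x)^*\in\CC^{2\times 2}$ be jointly measurable and stationary, that is, $B_{\xi\cdot\om}(x)=B_\om(x-\xi)$ and likewise for $V$. Throughout, $B_\om$ is continuous and divergence free, and
\begin{equation}
\label{eq-moment}
\EE\,M^4\;<\;\infty\;,\qquad
M(\om)\;=\;1+\esssup_{|x|\leq 3}\,\big(|B_\om(x)|+\|V_\om(x)\|\big)\;.
\end{equation}
The operator $D_\om$ of the introduction is defined with the vector potential
\begin{equation}
\label{eq-gauge}
A_\om(x)\;=\;\int_0^1 ds\;s\,B_\om(sx)\times x\;.
\end{equation}
Two continuous vector potentials with the same curl differ by the gradient of a $C^1$ function. Hence there are unitaries $U_\om(\xi)$, each the translation by $\xi$ followed by a gauge transformation, such that $U_\om(\xi)D_\om U_\om(\xi)^*=D_{\xi\cdot\om}$. Fields which are only $\ZZ^3$-ergodic are brought into this setting by a uniformly distributed shift of the origin in the unit cell. Then $\bar B$ includes the average over the cell.

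\vspace{.2cm}

\noindent{\bf Example (Anderson-type models):}
Let $Q$ be an open ball whose $\ZZ^3$-translates cover $\RR^3$. Let $w_k$, $k\geq 1$, be smooth Hermitian matrix functions with compact support in $Q$ such that $\sup_k2^k\|w_k\|_{C^r}<\infty$ for every $r$. Assume one of the following:

\vspace{.1cm}

\noindent (E) The $w_k$ are real scalar functions and their span is dense in $C_0(Q,\RR)$.

\noindent (M) $w_k=-\sigma\cdot a_k$ and the span of the $a_k$ is dense in $C_0(Q,\RR^3)$.

\vspace{.1cm}

\noindent The bounds on $w_k$ can always be achieved by rescaling. Let $\lambda_{n,k}$ be i.i.d.\ real random variables with a density and a finite fourth moment, and set
\begin{equation}
\label{eq-alloy}
D_\om\;=\;D^{\rm b}_\om+\sum_{n\in\ZZ^3}\sum_{k\geq 1}\lambda_{n,k}\,w_k(x-n)\;.
\end{equation}
The background $D^{\rm b}_\om$ is a Weyl operator with smooth $\ZZ^3$-ergodic fields which satisfy (\ref{eq-moment}) and are independent of the $\lambda_{n,k}$. The simplest choice is a constant magnetic field. Case (E) adds a random electric potential and case (M) a random magnetic field.
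\hfill $\diamond$

\section{Covariant families and traceclass estimates}

Let $\Mm$ be the von Neumann algebra of essentially bounded measurable operator families $S=(S_\om)$ with $U_\om(n)S_\om U_\om(n)^*=S_{n\cdot\om}$ for $n\in\ZZ^2\times\{0\}$. Let $\Nn\subset\Mm$ consist of the families which satisfy this relation for all $n\in\ZZ^3$. Bounded functions of $D$ lie in $\Nn$, and bounded functions of the position operator $X_3$ lie in $\Mm$. Let $\chi$ be the indicator function of $[0,1)^3$ and $\chi_N$, $N\in\NN$, that of $[0,N)^2\times\RR$. For positive elements of $\Nn$ and $\Mm$ respectively, set
$$
\TV(S)\;=\;\EE\,\Tr(\chi S_\om\chi)\;,\qquad
\TVh(S)\;=\;\frac{1}{N^2}\;\EE\,\Tr(\chi_NS_\om\chi_N)\;.
$$
By covariance $\TVh$ does not depend on $N$. Denote the Schatten classes by $\Ss_p$ and the translates of $\chi_1$ by $\chi_1^n$. Then
$$
\TVh(S^*S)\;=\;\sum_{n\in\ZZ^2}\EE\,\|\chi_1^nS\chi_1\|_2^2\;=\;\sum_{n\in\ZZ^2}\EE\,\|\chi_1S\chi_1^{-n}\|_2^2\;=\;\TVh(SS^*)\;.
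$$
So $\TVh$ is a faithful normal trace, the trace per unit area. The same calculation applies to $\TV$. Let $L^p(\TVh)$ be the ideal of those $S\in\Mm$ for which $\TVh(|S|^p)<\infty$, and define $L^p(\TV)\subset\Nn$ in the same way. Put $Y=X_3+\imath$. Summing over horizontal slabs of unit width shows
\begin{equation}
\label{eq-weight}
S\in L^2(\TV)\quad\Longrightarrow\quad Y^{-1}S\in L^2(\TVh)\;.
\end{equation}

\begin{lem}
\label{lem-local}
Let $D=D_0+Z$ be a Weyl operator and $R=(D-\imath)^{-1}$.

\noindent {\rm (i)} $\|\chi R^2\|_2\leq c\,(1+\esssup_{|x|\leq 3}\|Z(x)\|)^2$.

\noindent {\rm (ii)} Let $Z_n\to Z$ almost everywhere, with $\sup_n\|Z_n\|$ locally bounded. Then $\chi f(D_0+Z_n)\chi\to\chi f(D)\chi$ in trace norm for $f\in C_c(\RR)$.
\end{lem}

\bew Let $\tilde\chi$ be the indicator function of $\{|x|<3\}$. For smooth $\theta$ supported in this ball,
$$
\theta R\;=\;\tilde\chi(D_0-\imath)^{-1}\big(\theta-(\theta Z+\imath\sigma\cdot\nabla\theta)R\big)\;.
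$$
The factor $\tilde\chi(D_0-\imath)^{-1}$ is a product of $L^4$ functions of position and momentum, and thus lies in $\Ss_4$ \cite[Thm.~4.1]{Sim2}. If $\theta=1$ on the unit cube, then $\chi R=\chi\theta R$ and
$$
\chi R^2\;=\;(\chi R)(\theta R)-\imath\,(\chi R)\big((\sigma\cdot\nabla\theta)R\big)R\;.
$$
H\"older's inequality gives (i).

In (ii) the operators converge on the common core $C_c^\infty$, hence in the strong resolvent sense. If $T\in\Ss_p$ and $S_n^*\to S^*$ strongly, then $TS_n\to TS$ in $\Ss_p$. The two identities therefore show that $\chi R_n^2\to\chi R^2$ in $\Ss_2$. It remains to write $\chi f(D)\chi=\chi R^2\tilde f(D)(\chi R^2)^*$ with $\tilde f(E)=(1+E^2)^2f(E)$.
\eb

By (\ref{eq-moment}) and (\ref{eq-gauge}) it follows that
\begin{equation}
\label{eq-dos}
\TV\big((1+D^2)^{-2}\big)\;<\;\infty\;.
\end{equation}
Thus $L^2(\TV)$ and $L^2(\TVh)$ contain the injective elements $R^2$ and $Y^{-1}R^2$, and both traces are semifinite. Standard facts on such traces can be found in \cite{FK}. Let $\Pi\in\Mm$ be the indicator function of the half-space $x_3\geq 0$.

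\begin{prop}
\label{prop-flux}
Let $f\in C_c^\infty(\RR)$. Then $[\Pi,f(D)]\in L^1(\TVh)$. If $g$ is the sum of a constant and a function in $C_c^\infty(\RR)$, then
\begin{equation}
\label{eq-flux}
\TVh\big(g(D)[\Pi,f(D)]\big)\;=\;\imath\,\TV\big(\sigma_3\,(gf')(D)\big)\;.
\end{equation}
\end{prop}

\bew The argument $D$ will be dropped. Choose $e\in C_c^\infty(\RR)$ equal to $1$ near the support of $f$. By (\ref{eq-Duhamel}), the commutators $[f,X_3]$ and $[e,X_3]$ lie in $\Nn$. As $e,f\in L^2(\TV)$, also $[f,X_3]=[f,X_3]e+f[e,X_3]$ is in $L^2(\TV)$. Hence (\ref{eq-weight}) gives
$$
Y^{-2}f\;=\;\big(Y^{-1}f+Y^{-2}[f,X_3]\big)\,Y^{-1}e\;\in\;L^1(\TVh)\;.
$$
The same holds for $e$ and, by taking adjoints, for $fY^{-2}$ and $eY^{-2}$. By finite propagation speed, $[\Pi,e^{\imath tD}]$ is unchanged when multiplied on either side by the indicator function of $\{|x_3|\leq|t|\}$. So $[\Pi,f]Y^2$ and $Y^2[\Pi,e]$ are bounded, and $[\Pi,f]=[\Pi,f]e+f[\Pi,e]$ lies in $L^1(\TVh)$.

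Let $h(x)=\min(1,\max(0,x_3))$, so that $h'=\partial_3h$ is the indicator function of a slab of unit width. The products of $h-\Pi$ with $e$ or $f$, in either order, lie in $L^1(\TVh)$. By cyclicity, $\Pi$ can therefore be replaced by $h$ in (\ref{eq-flux}).

Suppose first that $g$ has compact support, and take $e=1$ also on this support. Then $gh'\sigma_3e\in L^1(\TVh)$. Multiplying (\ref{eq-Duhamel}) by $g$ on the left and by $e$ on the right gives an integral which converges in the trace norm of $\TVh$. Hence
$$
\TVh(g[h,f])\;=\;\TVh(g[h,f]e)\;=\;\imath\,\TVh(f'g\,h'\sigma_3e)\;=\;\imath\,\TVh(h'\sigma_3\,gf'\,h')\;=\;\imath\,\TV(\sigma_3\,gf')\;.
$$
For $g=1$, apply this to both terms of $\TVh([h,f])=\TVh(e[h,f])+\TVh(f[h,e])$.
\eb

\section{Winding numbers}

A unitary $\Uu\in\Mm$ will be called {\it admissible} if $\Uu^*\Pi\,\Uu-\Pi\in L^1(\TVh)$. Its winding number per unit area is the real number
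$$
\Wind(\Uu)\;=\;\TVh(\Uu^*\Pi\,\Uu-\Pi)\;.
$$

\begin{lem}
\label{lem-homotopy}
$\Wind$ is constant along norm-continuous paths of admissible unitaries.
\end{lem}

\bew The argument is that of \cite{ASS}. Let $\|\Uu_1-\Uu_2\|<\frac12$ and $P_j=\Uu_j^*\Pi\,\Uu_j$. Then $\|P_1-P_2\|<1$. The operator $S=1-P_1-P_2$ anticommutes with $P_1-P_2$, and it is invertible because $S^2=1-(P_1-P_2)^2$. So $P_1-P_2\in L^1(\TVh)$ is similar to its negative and has trace $0$.
\eb

For a self-adjoint or unitary operator $T$, let $\mult(T,\cdot)$ be the multiplicity function of its absolutely continuous part. For finitely many vectors, the Lebesgue density of their matrix spectral measure has rank at most $\mult(T,\cdot)$ almost everywhere. Along a total sequence of vectors these ranks increase to $\mult(T,\cdot)$. In particular, the multiplicity of a measurable family can be chosen jointly measurable. Let $d\zeta$ be normalized Lebesgue measure on the unit circle.

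\begin{thm}
\label{thm-wind}
Let $\Uu$ be admissible with $\Wind(\Uu)\neq 0$. Then, for every Borel subset $\Sigma$ of the circle of measure $|\Sigma|>0$,
$$
\EE\int_\Sigma d\zeta\;\mult(\Uu_\om,\zeta)\;=\;\infty\;.
$$
\end{thm}

\bew Put $\Phi=\Uu^*\Pi\,\Uu-\Pi$. For $|z|<1$ consider
$$
\Uu_z\;=\;(\Uu-z)(1-\bar z\,\Uu)^{-1}\;,\qquad
b_z\;=\;(1-|z|^2)^{1/2}\,(1-\bar z\,\Uu)^{-1}\;.
$$
The operator $\Uu_z$ is unitary. Multiplying out gives
$$
(\Uu^*-\bar z)\Pi(\Uu-z)-(1-z\,\Uu^*)\Pi(1-\bar z\,\Uu)\;=\;(1-|z|^2)\,\Phi\;,
$$
and therefore
$$
\Phi_z\;:=\;\Uu_z^*\Pi\,\Uu_z-\Pi\;=\;b_z^*\,\Phi\,b_z\;.
$$
Thus $\Uu_z$ is admissible, and $\TVh(\Phi_z)=\Wind(\Uu)$ by Lemma~\ref{lem-homotopy}.

The first expression for $\Phi_z$ shows $\pm\Phi_z\leq 1$, and the second shows $\pm\Phi_z\leq C_z:=b_z^*|\Phi|b_z$. For $s>0$, the ranges of $\one_{(s,\infty)}(\pm\Phi_z)$ and $\one_{[0,s]}(C_z)$ hence intersect trivially. This implies $\TVh(\one_{(s,\infty)}(\pm\Phi_z))\leq\TVh(\one_{(s,\infty)}(C_z))$. Integration over $0<s<1$ yields
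\begin{equation}
\label{eq-min}
|\Wind(\Uu)|\;\leq\;\TVh(\min(C_z,1))\;=\;\TVh(\min(S_z,1))\;,
\end{equation}
where
$$
S_z\;=\;|\Phi|^{1/2}\,\frac{1-|z|^2}{|\,\Uu-z|^2}\,|\Phi|^{1/2}\;.
$$
The equality in (\ref{eq-min}) holds because $C_z=T^*T$ and $S_z=TT^*$ with $T=|\Phi|^{1/2}b_z$. Note that $S_z$ is a Poisson integral, so that $\int d\zeta\,S_{r\zeta}=|\Phi|$.

Fix $N$ and an orthonormal basis $(u_j)$ of the range of $\chi_N$. Let $p_J$ project on the span of $u_1,\ldots,u_J$. Every unit vector $u$ satisfies $\langle u,\min(S_z,1)u\rangle\leq\min(\langle u,S_zu\rangle,1)$. Apply this to an eigenbasis of $p_JS_zp_J$ in $\Ran p_J$ and to the $u_j$ with $j>J$. Integrating (\ref{eq-min}) over $z\in r\Sigma$ then gives
$$
N^2\,|\Wind(\Uu)|\,|\Sigma|\;\leq\;\EE\int_\Sigma d\zeta\;\Tr\min(p_JS_{r\zeta}\,p_J,1)\;+\;\EE\sum_{j>J}\langle u_j,|\Phi|u_j\rangle\;.
$$
The matrix $p_JS_{r\zeta}\,p_J$ is the Poisson integral of the matrix spectral measure of $\Uu_\om$ for the vectors $|\Phi_\om|^{1/2}u_j$. As $r\uparrow 1$, it converges for almost every $\zeta$ to the density of this measure. The first integrand is thus bounded by $J$ and has a limit which is at most $\mult(\Uu_\om,\zeta)$. The last term tends to $0$ as $J\to\infty$, because the full sum has expectation $N^2\TVh(|\Phi|)<\infty$. Hence
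$$
N^2\,|\Wind(\Uu)|\,|\Sigma|\;\leq\;\EE\int_\Sigma d\zeta\;\mult(\Uu_\om,\zeta)\;,
$$
and $N$ is arbitrary.
\eb

\section{The chiral current}

A {\it switch function} is a real function $G\in C^\infty(\RR)$ equal to $0$ near $-\infty$ and to $1$ near $+\infty$. Following \cite{KS}, set
$$
\Uu(G)\;=\;\exp(-2\pi\imath\,G(D))\;.
$$

\begin{thm}
\label{thm-current}
The unitary $\Uu(G)$ is admissible and
$$
\Wind(\Uu(G))\;=\;2\pi\,\TV(\sigma_3G'(D))\;=\;\frac{\bar B_3}{2\pi}\;.
$$
Moreover, $\TV(\sigma f(D))=\frac{\bar B}{4\pi^2}\int f$ for all $f\in C_c^\infty(\RR)$.
\end{thm}

\bew Proposition~\ref{prop-flux} with $f=e^{-2\pi\imath G}-1$ and $g=e^{2\pi\imath G}$ gives admissibility and the first equality. The switch functions form a convex set. By Lemma~\ref{lem-homotopy}, the number $j(B,V)=\TV(\sigma_3G'(D))$ is therefore independent of $G$. By linearity,
\begin{equation}
\label{eq-j}
\TV(\sigma_3f(D))\;=\;j(B,V)\int f
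\end{equation}
for $f\in C_c^\infty(\RR)$. By (\ref{eq-dos}) this extends to Schwartz functions.

Next let us remove the potential. If $V$ is bounded, then replacing it by $sV$, $0\leq s\leq 1$, gives a norm-continuous path of admissible unitaries. So $j(B,V)=j(B,0)$. For general $V$, apply this to $V\one_{\{\|V\|\leq n\}}$ and let $n\to\infty$. Lemma~\ref{lem-local} and dominated convergence show again that $j(B,V)=j(B,0)$.

To remove the fluctuations of the field, set for $L\in\NN$
$$
B^L(x)=\frac{1}{L^3}\int_{[0,L]^3}\!dy\;B(x-y)\;,\qquad
a^L(x)=\frac{1}{L^3}\int_{[0,L]^3}\!dy\int_0^1\!ds\;B(x-sy)\times y\;.
$$
Both are stationary and continuous and satisfy (\ref{eq-moment}). As $B$ is divergence free, $\curl(B\times y)=(y\cdot\nabla)B$, so that $B=B^L+\curl a^L$. Gauge transformations commute with $\chi$ and $\sigma_3$. Therefore
$$
j(B,0)\;=\;j(B^L,-\sigma\cdot a^L)\;=\;j(B^L,0)\;.
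$$
By Wiener's pointwise and dominated ergodic theorems, almost surely $B^L(x)\to\bar B$ for almost every $x$, and $\sup_L\sup_{|x|\leq 3}|B^L(x)|$ lies in $L^4(\PP)$. The corresponding vector potentials (\ref{eq-gauge}) thus converge almost everywhere and locally boundedly. Lemma~\ref{lem-local} and dominated convergence give $j(B,0)=j(\bar B,0)$.

For the constant field, $D^2=(-\imath\nabla-A)^2-\sigma\cdot\bar B$. Let $\beta=|\bar B|$. By Mehler's formula, the heat kernel of $(-\imath\nabla-A)^2$ at time $1$ equals $(4\pi)^{-3/2}\beta/\sinh\beta$ on the diagonal. The matrix $\sigma_3e^{\sigma\cdot\bar B}$ has trace $2\bar B_3\sinh\beta/\beta$. So (\ref{eq-j}) with $f(E)=e^{-E^2}$ reads $2\bar B_3(4\pi)^{-3/2}=\sqrt\pi\,j(\bar B,0)$, that is, $j(\bar B,0)=\bar B_3/4\pi^2$. The other components follow by cyclic permutation of the coordinates.
\eb

\section{Existence of extended states}

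\begin{thm}
\label{thm-ac}
Let $B$ and $V$ be as in Section~\ref{sec-Ham} and suppose $\bar B\neq 0$. Then almost surely $\mult(D_\om,E)=\infty$ for almost every $E\in\RR$. In particular, $\sigma_{\rm ac}(D_\om)=\RR$.
\end{thm}

\bew One may assume $\bar B_3\neq 0$. For every interval $I$ with rational endpoints, the random variable $\int_IdE\,\arctan\mult(D_\om,E)$ is invariant and hence almost surely constant. So there is a non-random function $n(E)$ such that almost surely $\mult(D_\om,E)=n(E)$ almost everywhere.

Let $I$ be a bounded open interval. Choose a switch function with $G'>0$ on $I$ and $G'=0$ elsewhere. Then $E\mapsto e^{-2\pi\imath G(E)}$ maps $I$ diffeomorphically onto the circle without the point $1$, and it maps $\RR\setminus I$ to $1$. Thus $\mult(\Uu_\om(G),e^{-2\pi\imath G(E)})=n(E)$ for almost every $E\in I$. By Theorem~\ref{thm-current}, $\Wind(\Uu(G))\neq 0$. Theorem~\ref{thm-wind} then shows that $\{E\in I:n(E)\leq k\}$ is a null set for every $k\in\NN$.
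\eb

\section{Boundary values of the resolvent}
\label{sec-boundary}

In this section and the next, $D$ is a fixed Weyl operator with smooth $Z$, and $Q$ is the ball of the Example. Consider on $L^2(Q,\CC^2)$ the operators
$$
K(z)\;=\;\one_Q(D-z)^{-1}\one_Q\;,
$$
which are compact by the proof of Lemma~\ref{lem-local}. By the same lemma, the measure $\mu(I)=\Tr(\one_Q\one_I(D)\one_Q)$ is locally finite. Therefore
$$
\one_Q\one_I(D)\one_Q\;=\;\int_I\mu(dE)\,\kappa(E)\;,\qquad\kappa(E)\geq 0\;,\quad\Tr\kappa(E)=1\;.
$$

Two classical facts on Cauchy transforms $F_\nu(z)=\int\nu(dE)(E-z)^{-1}$ will be used. First, let $\nu$ be an $\Ss_2$-valued measure of finite total variation $\|\nu\|$. Then $F_\nu(E+\imath 0)$ exists in $\Ss_2$ almost everywhere, and
\begin{equation}
\label{eq-weak}
\big|\{E:\|F_\nu(E+\imath 0)\|_2>s\}\big|\;\leq\;c_0\,\|\nu\|/s
\end{equation}
with a universal constant $c_0$ (see \cite[Sec.~6.1]{Yaf} and \cite[Sec.~II.5]{Ste}). Second, a finite positive scalar measure $\nu$ which is singular satisfies Boole's equality (see \cite{PSZ} for a proof and the history):
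\begin{equation}
\label{eq-Boole}
\big|\{E:F_\nu(E+\imath 0)>s\}\big|\;=\;\nu(\RR)/s\;.
\end{equation}

\begin{lem}
\label{lem-rank}
For almost every $E$, the norm limit $K(E)=K(E+\imath 0)$ exists, and the positive operator $\rho(E)=\frac{1}{2\imath}(K(E)-K(E)^*)$ has rank $\mult(D,E)$. For all $f\in L^2(Q,\CC^2)$ one has $(D-E)K(E)f=f$ and $(D-E)\rho(E)f=0$ in $Q$.
\end{lem}

\bew For a bounded open interval $I$, the function $K(z)$ is the Cauchy transform of $\one_I\kappa\mu$ plus a term which is analytic across $I$. This gives the limit. The two equations follow by taking limits in the sense of distributions.

The same applies to the balls $Q_r\supset Q$ of large integer radius $r$, and yields operators $\rho_r(E)$. Their matrix elements are $\pi$ times the densities of the spectral measures, so $\mult(D,E)=\sup_r\rank\rho_r(E)$. By unique continuation, $\one_Q$ is injective on $\Ran\rho_r$. Hence
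$$
\rank\rho_r\;=\;\rank(\one_Q\rho_r)\;\leq\;\rank(\one_Q\rho_r^{1/2})\;=\;\rank(\one_Q\rho_r\one_Q)\;=\;\rank\rho\;.
$$
The reverse inequality is obvious.
\eb

The next lemma is an operator-valued form of the fact that the singular part of a measure can be read off from the large values of its Cauchy transform \cite{Pol}. An {\it open cone} is a norm-open set of non-zero compact operators which is invariant under multiplication by positive numbers. Let $\mu_{\rm s}$ be the singular part of $\mu$.

\begin{lem}
\label{lem-cone}
Let $\Oo$ be an open cone and $I$ a bounded open interval such that $\mu_{\rm s}\{E\in I:\kappa(E)\in\Oo\}>0$. Then
$$
\liminf_{s\to\infty}\;s\,\big|\{E\in I:K(E)\in\Oo,\;\|K(E)\|\geq s\}\big|\;>\;0\;.
$$
\end{lem}

\bew As $\Ss_2$ is separable, $\Oo$ contains a point $\kappa_0$ of the $\mu_{\rm s}$-essential range of $\kappa:I\to\Ss_2$. Choose $\delta>0$ such that $\|X-\kappa_0\|\leq 2\delta$ implies $X\in\Oo$ and $\|X\|\geq\delta$ for compact $X$. Put $\epsilon=\delta/4c_0$. By regularity, there is a compact Lebesgue null set $C\subset I$ with $\mu(C)>0$ on which $\|\kappa-\kappa_0\|_2\leq\epsilon$. There is also an open set $J$ with $C\subset J\subset I$ and $\mu(J\setminus C)\leq\epsilon\mu(C)$. Decompose
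$$
K(z)\;=\;g(z)\,\kappa_0+F_\nu(z)+K'(z)\;,\qquad
\nu\;=\;(\kappa-\kappa_0)\one_C\,\mu+\kappa\,\one_{J\setminus C}\,\mu\;.
$$
Here $g$ is the Cauchy transform of $\one_C\mu$, and $\|K'(z)\|\leq{\rm dist}(z,\RR\setminus J)^{-1}$. Note that $\|\nu\|\leq 2\epsilon\mu(C)$.

By (\ref{eq-Boole}), the set $\{g>s\}$ has measure $\mu(C)/s$. It lies within distance $\mu(C)/s$ of $C$. So for large $s$ it is contained in $J$, and $\|K'\|\leq\delta s$ on it. By (\ref{eq-weak}), $\|F_\nu\|_2\leq\delta s$ outside a set of measure $\mu(C)/2s$. On the remaining part of $\{g>s\}$, which has measure at least $\mu(C)/2s$, one gets $\|K/g-\kappa_0\|\leq 2\delta$. There $K\in\Oo$ and $\|K\|\geq\delta s$.
\eb

\section{Resonant couplings}

Let the $w_k$ be as in the Example. Let $\Lambda$ be the Banach space of real sequences with norm $\|\lambda\|=\sum_k2^{-k}|\lambda_k|$ and standard basis $(e_l)$. For $\lambda\in\Lambda$, the potential $W_\lambda=\sum_k\lambda_kw_k$ is smooth. For an energy $E$ as in Lemma~\ref{lem-rank}, define the closed set of resonant couplings
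$$
\Rr_E\;=\;\{\lambda\in\Lambda:\;1+K(E)W_\lambda\mbox{ is not invertible}\}\;.
$$
The aim is to show that $\Rr_E$ has codimension at least two. A set $\Gamma\subset\Lambda$ is called {\it thin} if there are $k_1\neq k_2$ and a constant $c$ such that
$$
\|\lambda-\lambda'\|\;\leq\;c\sum_{k\neq k_1,k_2}2^{-k}|\lambda_k-\lambda'_k|\;,\qquad\lambda,\lambda'\in\Gamma\;.
$$

\begin{prop}
\label{prop-thin}
If $\rank\rho(E)\geq 2$, then $\Rr_E$ is a countable union of thin sets.
\end{prop}

\bew The argument $E$ of $K$ and $\rho$ will be dropped. For $\lambda\in\Rr_E$ and $W=W_\lambda$, set
$$
\Kk_\lambda\;=\;\ker(1+KW)\;,\qquad
\Xx_\lambda\;=\;\{\varphi:\;(1+KW)\varphi\in\Ran\rho\}\;\supset\;\Kk_\lambda\;.
$$
By Lemma~\ref{lem-rank}, all elements of $\Xx_\lambda$ solve $(D+W-E)\varphi=0$ in $Q$. For $\psi\in\Kk_\lambda$, the number $\langle W\psi,KW\psi\rangle=-\langle W\psi,\psi\rangle$ is real. As $\rho\geq 0$, this gives
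\begin{equation}
\label{eq-closed}
\rho\,W\psi\;=\;0\;,\qquad K^*W\psi\;=\;-\psi\;.
\end{equation}
So $W$ maps $\Kk_\lambda$ injectively into $\ker(1+WK^*)$. It is onto because the two dimensions agree. Hence $\ker(1+WK^*)\subset\ker\rho$, and it follows that
\begin{equation}
\label{eq-dim}
\Ran\rho\;\subset\;\Ran(1+KW)\;,\qquad\dim\Xx_\lambda\;\geq\;\dim\Kk_\lambda+2\;.
\end{equation}
Let also $\lambda'\in\Rr_E$, $W'=W_{\lambda'}$ and $\psi'\in\Kk_{\lambda'}$. For $\varphi\in\Xx_\lambda$, the relations (\ref{eq-closed}) at $\lambda'$ yield
\begin{equation}
\label{eq-twopoint}
0\;=\;\langle(1+KW)\varphi,W'\psi'\rangle\;=\;\langle\varphi,(W'-W)\psi'\rangle\;.
\end{equation}

Call $\lambda\in\Rr_E$ {\it regular} if, for some $\psi\in\Kk_\lambda$, the map $\varphi\in\Xx_\lambda\mapsto(\langle\varphi,w_k\psi\rangle)_{k\geq 1}$ has complex rank at least $2$. The real parts of these sequences then form a real space of dimension at least $2$. So one can choose $\varphi_1,\varphi_2\in\Xx_\lambda$ and $k_1\neq k_2$ with ${\rm Re}\,\langle\varphi_i,w_{k_j}\psi\rangle=\delta_{ij}$. Make such a choice for every regular point. By separability, the regular points split into countably many classes with the following properties. In each class $k_1$ and $k_2$ are fixed, the chosen vectors are bounded, and any two points satisfy $|\langle\varphi_i,w_{k_j}(\psi'-\psi)\rangle|\leq\frac14$. For $d=\lambda'-\lambda$, equation (\ref{eq-twopoint}) then implies
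$$
|d_{k_i}|\;\leq\;\tfrac14\,(|d_{k_1}|+|d_{k_2}|)+c\sum_{k\neq k_1,k_2}2^{-k}|d_k|\;,\qquad i=1,2\;.
$$
Thus each class is thin.

In case (M) every point is regular. Indeed, let $0\neq\psi\in\Kk_\lambda$ and suppose that $\langle\varphi,w_k\psi\rangle=0$ for all $k$. Then $\varphi(x)^*\sigma_j\psi(x)=0$ on $Q$ for $j=1,2,3$. The matrix $\psi(x)\varphi(x)^*$ is hence a multiple of the identity and has rank at most one, so it vanishes. By unique continuation $\varphi=0$. The above map is therefore injective, and (\ref{eq-dim}) completes the proof in this case.

\vspace{.2cm}

It remains to treat the irregular points in case (E). Let $\lambda$ be irregular and $0\neq\psi\in\Kk_\lambda$. The $\varphi\in\Xx_\lambda$ with $\varphi(x)^*\psi(x)\equiv 0$ form a subspace of codimension at most one, which is orthogonal to $\psi$. Thus
\begin{equation}
\label{eq-pointwise}
\varphi\in\Xx_\lambda\,,\;\;\langle\varphi,\psi\rangle=0\quad\Longrightarrow\quad\varphi(x)^*\psi(x)=0\;\mbox{ on }Q\;.
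\end{equation}
If $\dim\Kk_\lambda\geq 2$, then (\ref{eq-dim}) and (\ref{eq-pointwise}) would give three non-zero solutions which are pairwise orthogonal in $\CC^2$ at every point. This contradicts unique continuation, so $\dim\Kk_\lambda=1$.

Fix an irregular point with potential $W_0$ and kernel $\CC\psi_0$. As $\Lambda$ is separable, it suffices to show that the irregular points in some neighborhood form a thin set. Choose $g\notin\Ran(1+KW_0)$ and linearly independent $f_1,f_2\in\Ran\rho$. For $W$ near $W_0$ in $C_0(Q,\RR)$, the operator
$$
L_W\;=\;1+KW+g\,\langle\psi_0,\cdot\,\rangle
$$
is invertible. Let $\varphi_i(W)$ be the component of $L_W^{-1}f_i$ orthogonal to $L_W^{-1}g$. Then
\begin{equation}
\label{eq-Grushin}
(1+KW)\,\varphi_i(W)\;=\;f_i+d_i(W)\,g\;,\qquad d_i(W)\in\CC\;,
\end{equation}
and $\varphi_i$ and $d_i$ are continuously differentiable in $W$. If $W=W_\lambda$ with $\lambda\in\Rr_E$, then $L_W^{-1}g$ spans $\Kk_\lambda$. By (\ref{eq-dim}), $\varphi_1(W)$ and $\varphi_2(W)$ are then linearly independent elements of $\Xx_\lambda$. By (\ref{eq-pointwise}), the pointwise determinant
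$$
\Theta(W)\;=\;\det\big(\varphi_1(W),\varphi_2(W)\big)\;\in\;L^1(Q)
$$
vanishes at all irregular points near the given one.

It is shown below that the derivative $\Theta'$ at $W_0$ has real rank at least $2$. By density, $\Theta'(w_{k_1})$ and $\Theta'(w_{k_2})$ are then linearly independent over $\RR$ for some $k_1,k_2$. Given $\epsilon>0$, any two zeros of $\Theta$ in a small enough neighborhood satisfy $\|\Theta'(W_\lambda-W_{\lambda'})\|\leq\epsilon\|\lambda-\lambda'\|$. For small $\epsilon$, they therefore form a thin set.

Suppose that $\Theta'$ has rank at most $1$. Then $\Theta'(v)$, $d_1'(v)$ and $d_2'(v)$ vanish for $v$ in a subspace ${\cal V}\subset C_0(Q,\RR)$ of codimension at most $5$. Write $\varphi_i=\varphi_i(W_0)$, and let $\dot\varphi_i$ be the derivative in a direction $v\in{\cal V}$. Differentiating (\ref{eq-Grushin}) and $\Theta$ gives, in $Q$,
\begin{equation}
\label{eq-linear}
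(D+W_0-E)\,\dot\varphi_i\;=\;-v\varphi_i\;,\qquad
\det(\dot\varphi_1,\varphi_2)+\det(\varphi_1,\dot\varphi_2)\;=\;0\;.
\end{equation}
On a small ball $Q'\subset Q$ where $\varphi_1\neq 0$, one has $\varphi_2=h\varphi_1$ with a smooth scalar function $h$. By unique continuation $h$ is not constant, so after shrinking $Q'$ one may assume $\nabla h\neq 0$. As both $\varphi_i$ are solutions, $(\sigma\cdot\nabla h)\varphi_1=0$.

Let $P$ be a properly supported parametrix of the elliptic operator $D+W_0-E$ on $Q'$. Its principal symbol is $\sigma\cdot\xi/|\xi|^2$ (see \cite[Sec.~18.1]{Hor} for the calculus). For $v\in{\cal V}$ with compact support in $Q'$, the functions $\dot\varphi_i+P(v\varphi_i)$ are smooth in $Q'$. By (\ref{eq-linear}), so is
$$
Tv\;=\;\det\big(\varphi_1,[P,h](v\varphi_1)\big)\;.
$$
Now $T$ is a scalar pseudodifferential operator of order $-2$. Because $(\sigma\cdot\nabla h)\varphi_1=0$, its principal symbol is
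$$
2\imath\,|\xi|^{-4}\,(\xi\cdot\nabla h)\,\det\big(\varphi_1,(\sigma\cdot\xi)\varphi_1\big)\;.
$$
The last two factors are non-zero linear forms in $\xi$, since the Pauli matrices have no common eigenvector. So at every point of $Q'$, $T$ is elliptic in some direction.

Take six distinct points $y_j\in Q'$ and real functions $v_j\in C_c(Q')$ which equal $|x-y_j|$ near $y_j$ and are smooth elsewhere. Some non-trivial real linear combination $v$ of them lies in ${\cal V}$. By rotation invariance, its wave front set contains all directions over one of the $y_j$. Hence $Tv$ is not smooth, a contradiction.
\eb

\section{Absence of singular spectrum}
\label{sec-pure}

The objects of Section~\ref{sec-boundary} associated with $D+W_\lambda$ are denoted by $K_\lambda$, $\mu_\lambda$ and $\kappa_\lambda$.

\begin{prop}
\label{prop-average}
Let $D$ be a Weyl operator with smooth $Z$ and $\mult(D,E)\geq 2$ almost everywhere. Let $\lambda\in\Lambda$ be random, with independent coordinates which have densities. Then $\mu_\lambda$ is almost surely absolutely continuous.
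\end{prop}

\bew Fix $l$. The closure $\Gamma$ of a thin set is thin, and $\Gamma+\RR e_l$ is a Borel set of probability zero. To see this, fix all coordinates other than $l,k_1,k_2$. If these three indices are distinct, the section of $\Gamma$ lies in a Lipschitz curve in $\RR^3$. Otherwise it is at most one point of $\RR^2$. In both cases its sum with a line is a Lebesgue null set.

By Lemma~\ref{lem-rank}, Proposition~\ref{prop-thin} and Fubini's theorem, it follows that for almost every $\lambda$ the line $\lambda+\RR e_l$ misses $\Rr_E$ for almost every $E$. For such $\lambda$ and $E$, the resolvent identity shows that
$$
K^t\;:=\;K_{\lambda+te_l}(E)\;=\;\big(1+K(E)W_{\lambda+te_l}\big)^{-1}K(E)
$$
exists for all real $t$, is continuous in $t$, and satisfies
\begin{equation}
\label{eq-resolvent}
K^t-K^{t'}\;=\;(t'-t)\,K^t\,w_l\,K^{t'}\;.
\end{equation}

The set of compact operators $X$ with $Xw_lX\neq 0$ can be covered by countably many open cones $\Oo$, for each of which there is $c>0$ with
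$$
\|Xw_lX'\|\;\geq\;c\,\|X\|\,\|X'\|\;,\qquad X,X'\in\Oo\;.
$$
Fix such a cone and $L\in\NN$, and put $I=(-L,L)$. By (\ref{eq-resolvent}), the set
$$
\Delta_s(E)\;=\;\{t\in\RR:\;K^t\in\Oo,\;\|K^t\|\geq s\}
$$
has diameter at most $2/(cs)$. By continuity, it does not meet a given bounded interval $J$ once $s$ is large. Consider the measurable function
$$
\gamma(\lambda)\;=\;\liminf_{s\in\NN,\;s\to\infty}\;s\,\big|\{E\in I:K_\lambda(E)\in\Oo,\;\|K_\lambda(E)\|\geq s\}\big|\;.
$$
Fatou's lemma, Fubini's theorem and dominated convergence give
$$
\int_Jdt\;\gamma(\lambda+te_l)\;\leq\;\liminf_{s\to\infty}\int_IdE\;s\,|\Delta_s(E)\cap J|\;=\;0\;.
$$
As $\lambda_l$ has a density and is independent of the other coordinates, $\gamma(\lambda)=0$ almost surely.

This holds simultaneously for the countably many choices of $l$, $\Oo$ and $L$. By Lemma~\ref{lem-cone}, almost surely
$$
\kappa_\lambda(E)\,w_l\,\kappa_\lambda(E)\;=\;0\qquad\mbox{for all $l$ and $\mu_{\lambda,{\rm s}}$-almost every $E$.}
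$$
For such $E$, every $\psi\in\Ran\kappa_\lambda(E)$ satisfies $\langle\psi,w_l\psi\rangle=0$ for all $l$. In case (E) this means $|\psi|^2=0$. In case (M) it means $\psi^*\sigma\psi=0$, and this vector has length $|\psi|^2$. So $\kappa_\lambda(E)=0$ in both cases. Since $\Tr\kappa_\lambda(E)=1$, the measure $\mu_{\lambda,{\rm s}}$ must vanish.
\eb

\begin{thm}
\label{thm-pure}
Let $D_\om$ be an Anderson-type model {\rm (\ref{eq-alloy})} of type {\rm (E)} or {\rm (M)} with $\bar B\neq 0$. Then almost surely the spectrum of $D_\om$ equals $\RR$ and is purely absolutely continuous.
\end{thm}

\bew Let $D$ be obtained from $D_\om$ by replacing $(\lambda_{0,k})_k$ with an independent copy $(\tilde\lambda_k)_k$. It has the same law as $D_\om$. By Theorem~\ref{thm-ac} it almost surely satisfies the hypothesis of Proposition~\ref{prop-average}. Condition on all the variables entering $D$. Then $D_\om=D+W_\lambda$, where the $\lambda_k=\lambda_{0,k}-\tilde\lambda_k$ are independent and have densities. Hence $L^2(Q,\CC^2)$ almost surely lies in the absolutely continuous subspace of $D_\om$. By stationarity the same holds for all the balls $Q+n$, $n\in\ZZ^3$, and they cover $\RR^3$.
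\eb

\section{Pauli and Dirac operators}

Let $\Sigma_\om=\sigma\cdot(-\imath\nabla-A_\om)$, and let $v_\om$ be a real scalar potential. The Pauli operator and the Dirac operator of mass $m\geq 0$ are
$$
H^{\rm P}_\om\;=\;\Sigma_\om^2\;=\;(-\imath\nabla-A_\om)^2-\sigma\cdot B_\om\;,\qquad
H^{\rm D}_\om\;=\;\begin{pmatrix}\Sigma_\om+v_\om&m\\ m&-\Sigma_\om+v_\om\end{pmatrix}\;.
$$

\begin{cor}
\label{cor-Pauli}
Let $B$ and $V=v$ satisfy the hypotheses of Section~\ref{sec-Ham}, and let $\bar B\neq 0$. Then almost surely:

\vspace{.1cm}

\noindent {\rm (i)} $\sigma_{\rm ac}(H^{\rm P}_\om)=[0,\infty)$.

\noindent {\rm (ii)} If $v=0$, then $\sigma_{\rm ac}(H^{\rm D}_\om)=(-\infty,-m]\cup[m,\infty)$.

\noindent {\rm (iii)} If $m=0$, then $\sigma_{\rm ac}(H^{\rm D}_\om)=\RR$.

\vspace{.1cm}

\noindent In each case the multiplicity is infinite almost everywhere on the stated set. The spectrum is purely absolutely continuous in {\rm (i)} and {\rm (ii)} if $\Sigma_\om$ is gauge equivalent to a model of type {\rm (M)}, and in {\rm (iii)} if $\Sigma_\om+v_\om$ is gauge equivalent to a model of type {\rm (E)} or {\rm (M)}.
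\end{cor}

\bew The Pauli operator is the square of $\Sigma_\om$. For $v=0$, diagonalizing a $2\times 2$ matrix in the spectral representation of $\Sigma_\om$ shows that $H^{\rm D}_\om$ is unitarily equivalent to the direct sum of $\pm(\Sigma_\om^2+m^2)^{1/2}$. The maps $E\mapsto E^2$ and $E\mapsto(E^2+m^2)^{1/2}$ are diffeomorphisms on each open half-line. So (i) and (ii) follow from Theorems~\ref{thm-ac} and~\ref{thm-pure} for $\Sigma_\om$. For $m=0$, the operator $H^{\rm D}_\om$ is the direct sum of $\Sigma_\om+v_\om$ and $-(\Sigma_\om-v_\om)$, and the two theorems apply to both $\Sigma_\om\pm v_\om$.
\eb

\end{document}
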